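\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\title[The Yang--Mills--Chern--Simons equation]{Infinitely many solutions of the\\ Yang--Mills--Chern--Simons equation\\ on closed three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{58E15, 53C07, 58E05}
\keywords{Yang--Mills connections, Chern--Simons term, Multivalued functionals, Morse index}

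\begin{abstract}
Let $M$ be a closed oriented Riemannian three-manifold, and couple the Yang--Mills energy of $SU(2)$-connections on $M$ to the Chern--Simons term with a non-zero real mass. We prove that, for every metric and every mass, the resulting multivalued functional has critical points of arbitrarily large energy. The main analytic step bounds the energy of a solution by its Morse index. It also shows that a Yang--Mills connection of finite index on $\R^3$ is flat.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed, connected and oriented Riemannian three-manifold. Every $SU(2)$-bundle over $M$ is trivial, so a connection is a one-form $A$ with values in $\mathfrak{su}(2)$. We identify this Lie algebra with Euclidean $\R^3$ endowed with the cross product. The curvature of $A$ is $F_A=dA+\frac12[A\wedge A]$, and we call $B_A:=*F_A$ its \textit{magnetic field}. The \textit{energy} and the \textit{Chern--Simons functional} are
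\[
Y(A):=\frac12\int_M|F_A|^2,\qquad
\CS(A):=\int_M\tfrac12\langle A\wedge dA\rangle+\tfrac16\langle A\wedge[A\wedge A]\rangle .
\]
Given a real number $m$, the \textit{mass}, the critical points of $Y-m\CS$ are the solutions of the \textit{Yang--Mills--Chern--Simons equation}
\begin{equation}\label{eq:main}
*d_AB_A\ =\ m\,B_A .
\end{equation}
This is the Riemannian version, with real coupling, of the topologically massive gauge theory of Schonfeld \cite{Sch81} and Deser, Jackiw and Templeton \cite{DJT82}. The real coupling arises for static gauge fields in the presence of a chiral chemical potential \cite{RW85}. For abelian connections, \eqref{eq:main} is the eigenvalue problem of the curl operator $*d$.
\medskip

We ask whether \eqref{eq:main} has non-flat solutions when both the metric and the mass are prescribed. A gauge transformation $u:M\to SU(2)$ changes $\CS$ by $\kappa\deg u$, where $\kappa\neq0$ is a universal constant. Hence $Y-m\CS$ is multivalued on the space of gauge classes, and it is unbounded in both directions. The question thus belongs to the Morse theory of multivalued functionals proposed by Novikov \cite{Nov82}. Our main result answers it with no restriction on the data.

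\begin{theorem}\label{thm:main}
For every $(M,g)$ and every $m\neq0$, equation \eqref{eq:main} has smooth solutions of arbitrarily large energy. In particular, it has infinitely many non-flat solutions which are pairwise not gauge equivalent.
\end{theorem}

Let $\Sigma\subset\R$ be the set of eigenvalues of $*d$ on $M$ and on its finitely many double covers. It is a discrete set containing $0$. Outside $\Sigma$ our solutions are genuinely non-abelian.

\begin{corollary}\label{cor:hol}
If $m\notin\Sigma$, then \eqref{eq:main} has solutions of arbitrarily large energy whose holonomy group is all of $SU(2)$.
\end{corollary}

The earlier constructions known to us rely on a symmetric ansatz; see for instance D'Hoker and Vinet \cite{DV85}. We are not aware of an existence theorem for a general metric and a prescribed mass. For $m=0$ the functional is single-valued and bounded below, and it satisfies the Palais--Smale condition by the work of Uhlenbeck \cite{Uhl82} (see also \cite{Par92}). For $m\neq0$ a bound on the action gives no bound on the energy. One may minimize $Y$ on a level set of $\CS$, but then $m$ is an uncontrolled Lagrange multiplier. The usual remedy is the monotonicity argument of Struwe \cite{Str88}, which reaches only almost every value of the parameter. For closed magnetic geodesics, the one-dimensional model of our problem, exceptional values do occur, as the horocycle flow shows (see \cite{Con06}).
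\medskip

We reach every mass by controlling the energy through the Morse index instead of the action. The second variation at a solution is
\begin{equation}\label{eq:Q}
Q_{A,m}(a):=\int|d_Aa|^2+\langle F_A,[a\wedge a]\rangle-m\,\langle a,*d_Aa\rangle .
\end{equation}
For an open set $U$, let $\ind(A;U)$ be the supremum of the dimensions of the spaces of smooth forms, compactly supported in $U$, on which $Q_{A,m}$ is negative definite. We call $A$ \textit{stable} in $U$ if this number is zero.

\begin{theorem}\label{thm:index}
For every $m_0\geq0$ there is a constant $C=C(M,g,m_0)$ such that every solution of \eqref{eq:main} with $|m|\leq m_0$ satisfies
\[
Y(A)\ \leq\ C\,\big(1+\ind(A;M)\big)^4 .
\]
\end{theorem}

The estimate is local and includes the case $m=0$. By scaling it yields a Liouville theorem, in which nothing is assumed about the energy or the growth of the curvature.

\begin{theorem}\label{thm:liouville}
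A smooth $SU(2)$ Yang--Mills connection on $\R^3$ which has finite index, or is stable outside a compact set, is flat.
\end{theorem}

Both statements fail for the group $U(1)$, since every abelian Yang--Mills field is stable. They are gauge-theoretic counterparts of the results of Bahri and Lions on superlinear elliptic equations \cite{BL92}. Their proof combines three classical observations. The first is that the curvature provides test forms for the second variation, an idea used on compact homogeneous spaces by Bourguignon and Lawson \cite{BL81} and by Stern \cite{Ste10}. Here it shows that the magnetic field of a stable solution varies slowly. The second is the instability of a constant magnetic field, found by Nielsen and Olesen \cite{NO78}. Together they bound the energy in every stable ball. The third is the conservation of the stress tensor \cite{Pri83}, which carries the bound from a spherical shell to the region that it encloses.

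To derive Theorem \ref{thm:main} we use the Klein four-group of constant gauge transformations. Its homology grows linearly with the degree, whereas the homology of each proper subgroup has bounded dimension. This is the mechanism behind the localization theorems of Borel and Quillen \cite{Qui71}. The homology carried by the trivial connection can be pushed to lower and lower sheets of the action, and a compact set of solutions is too small to account for this. The count is in the spirit of the equivariant Novikov inequalities of Braverman and Farber \cite{BF97}. To gain compactness we penalize large energies. As in the work of Benci and Giannoni \cite{BG92}, the critical points created by the penalization are harmless because of their Morse index.

We do not know whether solutions with full holonomy also exist for all non-zero $m\in\Sigma$, nor what the best exponent in Theorem \ref{thm:index} is.
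\medskip

The paper is organized as follows. In Section \ref{sec:form} we regard \eqref{eq:main} as the equation for the zeros of a closed one-form, and we discuss its symmetries and its compactness properties. Section \ref{sec:stable} contains the estimate for stable solutions. From it we deduce Theorems \ref{thm:index} and \ref{thm:liouville} in Section \ref{sec:index}. Theorem \ref{thm:main} and Corollary \ref{cor:hol} are proved in Section \ref{sec:exist}.

\section{The Yang--Mills--Chern--Simons 1-form}\label{sec:form}

This section sets up the variational framework. We use two standard results due to Uhlenbeck \cite{Uhl82}; see \cite{Weh04} for detailed proofs.
\begin{itemize}
\item[(U1)] On a compact three-manifold, possibly with boundary, a sequence of $H^1$-connections with curvature bounded in $L^2$ has a subsequence which converges weakly in $H^1$ after $H^2$ gauge transformations.
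\item[(U2)] A weak Yang--Mills connection of class $H^1$ becomes smooth in the interior after an $H^2$ gauge transformation.
\end{itemize}
The proof of (U2), a bootstrap in Coulomb gauge, applies equally to \eqref{eq:main}, whose right-hand side is of lower order.

\subsection{The configuration space and its symmetries}

Let $\cA$ be the space of $H^1$-connections. Fix $x_0\in M$, and let $\cG$ be the group of $H^2$-maps $u:M\to SU(2)$ with $u(x_0)=1$. It acts freely on $\cA$, and $\cA\to\cB:=\cA/\cG$ is a principal bundle over a smooth Hilbert manifold. We give $\cB$ the quotient metric of the gauge-invariant norm
\[
\|a\|_A^2:=\int_M|\nabla_Aa|^2+|a|^2 .
\]
This metric is complete. Indeed, the inequalities of Kato and Sobolev give $\|a\|_{L^4}\leq C\|a\|_A$, with $C$ independent of $A$. A path of finite length in $\cA$ is therefore bounded in $L^4$. Along such a path $\|a\|_{H^1}\leq C'\|a\|_A$, so the path converges in $H^1$.

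The group $\cG$ is homotopy equivalent to the space of based continuous maps $M\to S^3$. Its components are labelled by the degree, and its homotopy groups are finitely generated. Hence $\pi_1(\cB)=\Z$, and the universal cover $\widetilde\cB$ is the quotient of $\cA$ by the identity component of $\cG$. Both $Y$ and $\CS$ are smooth functions on $\widetilde\cB$.

Constant gauge transformations define isometric actions of $SO(3)=SU(2)/\{\pm1\}$ on $\cB$ and on $\widetilde\cB$. They preserve $Y$ and $\CS$. Since $SO(3)$ is connected, it commutes with the deck transformations. We restrict the action to the subgroup
\[
\Gamma:=\{\pm1,\pm\mathbf i,\pm\mathbf j,\pm\mathbf k\}/\{\pm1\}\ \cong\ \Z_2\times\Z_2 .
\]
All homology groups have coefficients in $\Z_2$, and $H^\Gamma_*(Z):=H_*(Z\times_\Gamma E\Gamma)$. Recall that $H^*(B\Gamma)$ is a polynomial ring in two variables of degree one, so that $\dim H_j(B\Gamma)=j+1$.

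\begin{lemma}\label{lem:top}
The following statements hold.
\begin{enumerate}
\item The fixed set $\cF\subset\cB$ of $\Gamma$ is finite and non-empty. The fixed set in $\widetilde\cB$ is its full preimage $\widetilde\cF$.
\item The space $H_j^\Gamma(\widetilde\cB)$ is finite-dimensional for every $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
An element of $SU(2)$ fixes $[A]\in\cB$ exactly when it commutes with the holonomy of $A$ at $x_0$. Thus $\cF$ consists of the connections with holonomy in $\{\pm1\}$. They are flat, and they are classified by the finite group $\operatorname{Hom}(\pi_1(M),\{\pm1\})$. Each of them is fixed by the connected group $SO(3)$, and hence so are its lifts. This proves (1).

The space $\widetilde\cB$ is simply connected and has finitely generated homotopy groups. By a theorem of Serre its homology is finite-dimensional in each degree. Statement (2) follows from the spectral sequence of $\widetilde\cB\times_\Gamma E\Gamma\to B\Gamma$.
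\end{proof}

\subsection{Compactness on the sublevel sets of the energy}

Let $h:\R\to\R$ be a smooth function with $h'\geq1$, and let $m\in\R$. We define the closed $\Gamma$-invariant one-form
\[
\eta_h:=h'(Y)\,dY-m\,d\!\CS\ \in\ \Omega^1(\cB),
\]
where
\[
dY[a]=\int_M\langle F_A,d_Aa\rangle,\qquad d\!\CS[a]=\int_M\langle B_A,a\rangle .
\]
Its lift to $\widetilde\cB$ has the primitive $h(Y)-m\CS$. When $h$ is the identity we simply write $\eta$.

\begin{lemma}\label{lem:zeros}
The zeros of $\eta_h$ are the classes $[A]$ which solve \eqref{eq:main} with mass $m'=m/h'(Y(A))$. At a zero the Hessian is Fredholm, and its Morse index is finite and at least $\ind(A;M)-1$. The critical values of $h(Y)-m\CS$ form a null set.
\end{lemma}

\begin{proof}
The first assertion is clear, and by (U2) we may take $A$ smooth. The Hessian is induced by the quadratic form
\[
h'(Y)\,Q_{A,m'}+h''(Y)\,dY\otimes dY,
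\]
and gauge directions lie in the kernel of both summands. The second summand has rank at most one, which gives the lower bound for the index. The space $T_{[A]}\cB$ contains a copy of $\ker d_A^*$ of codimension at most three. By the Weitzenb\"ock formula \eqref{eq:weitz} below, $Q_{A,m'}$ differs from $\|\cdot\|_A^2$ on $\ker d_A^*$ by a compact form. So the Hessian is Fredholm and has finite index.

Near each zero, the Lyapunov--Schmidt reduction gives a smooth function of finitely many variables with the same critical values. The last assertion follows from Sard's theorem.
\end{proof}

\begin{proposition}\label{prop:ps}
A sequence in $\cB$ along which $Y$ is bounded and $|\eta_h|\to0$ has a convergent subsequence.
\end{proposition}

\begin{proof}
By (U1) and the compactness of $SU(2)$, a subsequence has representatives $A_n=A+a_n$ with $a_n\rightharpoonup0$ in $H^1$. Then $a_n\to0$ in $L^4$, the norms $\|a_n\|_{A_n}$ are bounded, and $F_{A_n}\rightharpoonup F_A$ in $L^2$. We evaluate $\eta_h$ on $a_n$. As $d\!\CS[a_n]\to0$ and $h'\geq1$, we find
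\[
o(1)=\int_M\langle F_{A_n},d_{A_n}a_n\rangle
=\int_M\big\langle F_{A_n},\,F_{A_n}-F_A+\tfrac12[a_n\wedge a_n]\big\rangle .
\]
Hence $F_{A_n}\to F_A$ in $L^2$, and therefore $da_n\to0$ in $L^2$.

The Hodge decomposition now gives $a_n=d\xi_n+b_n$, where $b_n\to0$ in $H^1$, $\xi_n\rightharpoonup0$ in $H^2$ and $\xi_n(x_0)=0$. In particular, $\xi_n\to0$ in $C^0\cap W^{1,4}$. The gauge transformation $\exp(-\xi_n)\in\cG$ sends $A_n$ to
\[
A+b_n+P_1(\xi_n)\,d\xi_n+P_2(\xi_n)\,A_n,
\]
where $P_1$ and $P_2$ are smooth matrix-valued functions vanishing at the origin. Since $d\xi_n$ and $A_n$ are bounded in $H^1$, the last two terms tend to zero in $H^1$.
\end{proof}

\subsection{Removing degenerate zeros}

We recall the theorem of Marino and Prodi \cite{MP75}. Suppose that a smooth function on a Hilbert manifold has a compact critical set, along which its Hessian is Fredholm. Then it can be made a Morse function by adding an arbitrarily $C^2$-small function supported in a prescribed neighbourhood of that set. The usual induction on isotropy groups \cite{Was69} gives the following equivariant version.

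\begin{lemma}\label{lem:perturb}
Let $m\neq0$, and let $\mathcal U\subset\cB$ be a $\Gamma$-invariant open set in which the zero set $K$ of $\eta_h$ is compact. There are arbitrarily $C^2$-small invariant functions $p$, supported arbitrarily close to $K$, with the following properties:
\begin{enumerate}
\item the form $\eta_h+dp$ has finitely many zeros in $\mathcal U$, and they are non-degenerate and of finite index;
\item every sequence in $\operatorname{supp}p$ with $|\eta_h+dp|\to0$ has a convergent subsequence.
\end{enumerate}
\end{lemma}

\begin{proof}
The primitive of $\eta_h$ descends to a map $\cB\to\R/m\kappa\Z$. By Lemma \ref{lem:zeros} this map is not onto on $K$. So $\eta_h$ has an invariant primitive near $K$.

In a small chart around a point of $K$, the gradient is the sum of a positive definite operator, an operator of finite rank, and a map with small Lipschitz constant. Such a map is proper on small closed balls, and its derivative is Fredholm with finite Morse index. This description persists under $C^2$-small perturbations. Thus (2) holds, and the zero set remains compact throughout the construction.

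We treat the subgroups $H\subset\Gamma$ in order of decreasing size. The zeros in the strata already treated are non-degenerate, hence isolated. So the zeros with isotropy group exactly $H$ form a compact subset of their stratum, on which $\Gamma/H$ acts freely. Apply the theorem of Marino and Prodi to the quotient of this stratum. Extend the perturbation invariantly by means of a tubular neighbourhood, keeping its support away from the earlier strata.

By symmetry, the zeros lying in the stratum are the critical points of the restricted function, and now there are finitely many of them. Near each one we add, invariantly, a small multiple of the cut-off squared distance from it. This makes the full Hessian invertible and creates no new zeros in the stratum. After the last subgroup we obtain (1).
\end{proof}

\section{The energy of stable solutions on small balls}\label{sec:stable}

In this section and the next one we fix $m_0\geq0$ and assume $|m|\leq m_0$. Connections are smooth, and they need only be defined near the closure of the ball under consideration. We write $B=B_A$, and we denote geodesic balls by $D_r(x)$. All radii are at most $r_0$, where $r_0\leq1$ is small in terms of $(M,g)$. The letter $C$ stands for constants depending only on $(M,g)$ and $m_0$.

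Our first aim is to show that the magnetic field of a stable solution varies slowly.

\begin{lemma}\label{lem:cacc}
If $A$ solves \eqref{eq:main} and is stable in $D_{2s}(y)$, then
\[
\int_{D_{3s/2}(y)}|\nabla_AB|^2\ \leq\ \frac{C}{s^2}\int_{D_{2s}(y)}|B|^2 .
\]
\end{lemma}

\begin{proof}
For a compactly supported one-form $a$, the Weitzenb\"ock formula reads
\begin{equation}\label{eq:weitz}
\int|d_Aa|^2+|d_A^*a|^2=\int|\nabla_Aa|^2+\operatorname{Ric}(a,a)+\langle F_A,[a\wedge a]\rangle .
\end{equation}
We use it to eliminate the curvature from \eqref{eq:Q}:
\[
Q_{A,m}(a)=\int2|d_Aa|^2+|d_A^*a|^2-|\nabla_Aa|^2-\operatorname{Ric}(a,a)-m\langle a,*d_Aa\rangle .
\]
Take $a=\varphi B$, where $\varphi:D_{2s}(y)\to[0,1]$ has compact support, equals $1$ on $D_{3s/2}(y)$, and satisfies $|d\varphi|\leq C/s$. Equation \eqref{eq:main} and the Bianchi identity $d_A^*B=0$ give
\[
|d_Aa|\leq(|d\varphi|+m_0)\,|B|,\qquad|d_A^*a|\leq|d\varphi|\,|B| .
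\]
The assertion now follows from $Q_{A,m}(a)\geq0$.
\end{proof}

On the other hand, a field that does not vary at all is unstable. The next lemma is the computation of Nielsen and Olesen \cite{NO78}.

\begin{lemma}\label{lem:NO}
There is $L>0$ with the following property. If $A$ is a connection on the Euclidean ball of radius $L$ with $\nabla_AB=0$ and $|B|=1$, then $Q_{A,0}(a)<0$ for some compactly supported $a$.
\end{lemma}

\begin{proof}
The components $B_1,B_2,B_3$ are parallel, so $[F_{ij},B_k]=0$ for all indices. Hence they commute with each other, and in $\mathfrak{su}(2)$ this makes them proportional. After a rotation of the coordinates we have $B=dx_3\otimes\xi$, where $\xi$ is a parallel unit section. In the radial gauge $\xi$ is constant and $A=\frac12(x_1dx_2-x_2dx_1)\otimes\xi$.

Identify $\xi^\perp$ with $\C$ so that $[\xi,\cdot\,]$ is multiplication by $i$, and put $z=x_1+ix_2$. On forms with values in $\xi^\perp$ we have $d_A=d+\frac14(\bar z\,dz-z\,d\bar z)\wedge$. The form $a_0:=e^{-|z|^2/4}\,d\bar z$ therefore satisfies
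\[
d_Aa_0=0,\qquad\langle F_A,[a_0\wedge a_0]\rangle=-2e^{-|z|^2/2}=-|a_0|^2 .
\]
Let $\chi$ be a cut-off function supported in the ball, equal to $1$ on the ball of radius $L/2$, with $|d\chi|\leq4/L$. Then
\[
Q_{A,0}(\chi a_0)\ \leq\ \int\big(|d\chi|^2-\chi^2\big)\,|a_0|^2 .
\]
The positive term is $O(1/L)$ and the negative term has order $L$. So the right-hand side is negative for large $L$.
\end{proof}

A compactness argument turns this example into an inequality of Poincar\'e type.

\begin{lemma}\label{lem:poincare}
If $A$ solves \eqref{eq:main} and is stable in $D_s(y)$, then
\[
\int_{D_s(y)}|B|^2\ \leq\ \frac Cs+Cs^2\int_{D_s(y)}|\nabla_AB|^2 .
\]
\end{lemma}

\begin{proof}
Suppose that the inequality fails with $C=n$ for a solution $A_n$ of mass $m_n$ on $D_{s_n}(y_n)$. Let $b_n^2$ be the average of $|B_{A_n}|^2$ over this ball. Then $b_ns_n^2\to\infty$, and in particular $b_n\to\infty$.

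Replace $g$ by $b_ng$ and $m_n$ by $m_n/\sqrt{b_n}$. This preserves both the equation and stability. From now on all quantities refer to the new metric, and $B_n$ denotes the magnetic field. The ball has radius $\rho_n=\sqrt{b_n}\,s_n\to\infty$. The average of $|B_n|^2$ over it is $1$, while the average of $\rho_n^2|\nabla_{A_n}B_n|^2$ is at most $1/n$. By the inequalities of Kato and Poincar\'e, the average of $(|B_n|-1)^2$ tends to zero.

Let $L$ be as in Lemma \ref{lem:NO}. A maximal family of disjoint balls of radius $L$ inside our ball fills a fraction of its volume which is bounded away from zero. Hence one ball $D^n$ of the family satisfies
\begin{equation}\label{eq:good}
\int_{D^n}(|B_n|-1)^2+|\nabla_{A_n}B_n|^2\ \longrightarrow\ 0 .
\end{equation}
In normal coordinates on $D^n$ the metrics converge smoothly to the Euclidean one, and the masses tend to zero. By (U1) we may assume that $A_n\to A$ weakly in $H^1$ and strongly in $L^4$.

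By \eqref{eq:good} and Kato's inequality, $|B_n|$ is bounded in $H^1$, hence in $L^4$. Writing $\nabla B_n=\nabla_{A_n}B_n-[A_n,B_n]$, we see that $B_n$ is bounded in $H^1$. Therefore $B_n\to B_A$ weakly in $H^1$ and strongly in $L^4$, and the limit satisfies
\[
|B_A|=1,\qquad\nabla_AB_A=0 .
\]
For a fixed test form every term of \eqref{eq:Q} passes to the limit. So $Q_{A,0}\geq0$ on smooth compactly supported forms and, by density, on $H^1_0$. Moreover, $A$ is a weak Yang--Mills connection, and by (U2) we may take it smooth. This contradicts Lemma \ref{lem:NO}.
\end{proof}

The inequalities in Lemmas \ref{lem:cacc} and \ref{lem:poincare} go in opposite directions. Applying them at two different scales gives the main estimate of this section.

\begin{proposition}\label{prop:stable}
If $A$ solves \eqref{eq:main} and is stable in $D_{2r}(x)$, then
\[
\int_{D_r(x)}|B|^2\ \leq\ \frac Cr .
\]
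\end{proposition}

\begin{proof}
Since $A$ is smooth, the number
\[
\Theta:=\sup\Big\{\,s\int_{D_s(y)}|B|^2\ \Big|\ s\leq r,\ D_{2s}(y)\subset D_{2r}(x)\Big\}
\]
is finite. Let $0<\delta\leq1/2$, and suppose that $s\leq r/2$ and $D_{4s}(y)\subset D_{2r}(x)$. Cover $D_s(y)$ by at most $C\delta^{-3}$ balls of radius $\delta s$, centred in $D_s(y)$, such that no point lies in more than $C$ of them. We sum Lemma \ref{lem:poincare} over these balls and then apply Lemma \ref{lem:cacc}:
\[
s\int_{D_s(y)}|B|^2\ \leq\ C\delta^{-4}+C\delta^2s^3\int_{D_{3s/2}(y)}|\nabla_AB|^2\ \leq\ C\delta^{-4}+C\delta^2\,\Theta .
\]
Every ball $D_s(y)$ in the definition of $\Theta$ is covered by a bounded number of balls of radius $s/4$ centred in it, and the last estimate applies to each of them. Hence $\Theta\leq C\delta^{-4}+C\delta^2\Theta$, with $C$ independent of $\delta$. Choosing $\delta$ with $C\delta^2\leq1/2$ bounds $\Theta$.
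\end{proof}

\section{Energy bounds for solutions of finite index}\label{sec:index}

A solution of finite index is stable in one of sufficiently many concentric shells. We pass from such a shell to the ball inside it by means of the \textit{stress tensor}
\[
T_{ij}:=\tfrac12|B|^2g_{ij}-\langle B_i,B_j\rangle .
\]
The Chern--Simons term does not involve the metric, so it does not affect the conservation law.

\begin{lemma}\label{lem:stress}
If $A$ solves \eqref{eq:main}, then $\operatorname{div}T=0$ and $\operatorname{tr}T=\frac12|B|^2$.
\end{lemma}

\begin{proof}
The formula for the trace is immediate. In an oriented orthonormal frame, the Bianchi identity and \eqref{eq:main} give
\[
\nabla_iT_{ij}=\langle B_i,\nabla_jB_i-\nabla_iB_j\rangle=m\,\epsilon_{jik}\langle B_i,B_k\rangle=0 . \qedhere
\]
\end{proof}

\begin{proposition}\label{prop:local}
Let $A$ solve \eqref{eq:main} on $D_{2r}(x)$, and let $N$ be its index in $D_{2r}(x)\setminus\overline{D_r(x)}$. Then
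\[
r\int_{D_r(x)}|B|^2\ \leq\ C\,(1+N)^4 .
\]
\end{proposition}

\begin{proof}
Let $\rho$ be the distance from $x$, and put $s:=r/(5N+5)$. Divide $\{r<\rho<2r\}$ into $N+1$ disjoint open shells of thickness $5s$. Forms with disjoint supports are orthogonal for $Q_{A,m}$. So $A$ is stable in one of the shells, say $\{|\rho-\rho_0|<5s/2\}$.

The thinner shell $U:=\{|\rho-\rho_0|\leq s/2\}$ is covered by at most $C(r/s)^2$ balls of radius $s$ centred in $U$. Their doubles lie in the stable shell, so Proposition \ref{prop:stable} yields
\begin{equation}\label{eq:shell}
\int_U|B|^2\ \leq\ C\,\frac{r^2}{s^3}.
\end{equation}

Let $\chi(\rho)$ be a cut-off function equal to $1$ for $\rho\leq\rho_0-s/2$ and to $0$ for $\rho\geq\rho_0+s/2$, with $|\chi'|\leq2/s$. Consider the vector field $Z:=\chi(\rho)\,\rho\nabla\rho$. On $U$ we have $|\nabla Z|\leq Cr/s$. For $\rho<\rho_0-s/2$ we have $\nabla Z=g+O(r_0^2)$, and so $\langle T,\nabla Z\rangle\geq\frac14|B|^2$ there, since $r_0$ is small. By Lemma \ref{lem:stress} the integral of $\langle T,\nabla Z\rangle$ vanishes. Together with \eqref{eq:shell}, this gives
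\[
\int_{D_r(x)}|B|^2\ \leq\ C\,\frac rs\int_U|B|^2\ \leq\ C\,\frac{r^3}{s^4}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
Cover $M$ by finitely many balls of radius $r_0/2$, and apply Proposition \ref{prop:local} to each of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
For $m=0$, the equation, the index and the quantity $r\int_{D_r}|B|^2$ are invariant under dilations. Any Euclidean ball can be scaled down and placed in a fixed flat torus. So Proposition \ref{prop:local} holds on $\R^3$ for all $r>0$ with a single constant. Under either hypothesis $N$ stays bounded as $r\to\infty$. Hence $\int_{D_r(0)}|B|^2\to0$, and $A$ is flat.
\end{proof}

\begin{remark}
Theorems \ref{thm:index} and \ref{thm:liouville} hold for every compact semisimple structure group. The choice of $SU(2)$ was used only in Lemma \ref{lem:NO}. In general the commuting elements $B_k$ lie in a Cartan subalgebra, and for some root $\alpha$ the vector $(\alpha(B_k))_k\in\R^3$ has length bounded away from zero. The same computation then applies to forms with values in the root plane of $\alpha$.
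\end{remark}

\section{Solutions of large energy on closed three-manifolds}\label{sec:exist}

We now prove Theorem \ref{thm:main}. Fix $m\neq0$ and assume, towards a contradiction, that all solutions of \eqref{eq:main} satisfy $Y<R_0$ for some $R_0$. We first replace $\eta$ by a form to which Morse theory applies. The order of the following three choices matters.
\medskip

\textit{The degree $j$.} By Proposition \ref{prop:ps} the zero set of $\eta$ is compact. Lemma \ref{lem:perturb} gives an invariant function $p_0$, supported in $\{Y<R_0\}$, such that $\eta+dp_0$ has finitely many zeros in $\cB$, all non-degenerate. We call them the \textit{low zeros}. The points of $\cF$ are isolated fixed points, so their tangent spaces contain no non-zero invariant vector. In particular, they are low zeros. We set
\begin{equation}\label{eq:j}
j:=\#\{\text{low zeros outside }\cF\}+\sum_{z\in\cF}\lambda(z),
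\end{equation}
where $\lambda$ denotes the Morse index for $\eta+dp_0$.
\medskip

\textit{The chains $w_i$.} Let $t$ be the generator of the deck group which lowers $-m\CS$ by $P:=|m\kappa|>0$. By Lemma \ref{lem:top}(1), $H_j^\Gamma(\widetilde\cF)$ is a free $\Z_2[t,t^{-1}]$-module of rank
\begin{equation}\label{eq:sigma}
\sigma:=(j+1)\,\#\cF\ \geq\ j+1 .
\end{equation}
Choose cycles $e_1,\dots,e_\sigma$ representing a basis, each carried by a single point of $\widetilde\cF$. The group $H^\Gamma_j(\widetilde\cB)$ is finite by Lemma \ref{lem:top}(2), so some power $t^q$ with $q\geq1$ acts trivially on it. Hence there are singular chains $w_i$ in $\widetilde\cB\times_\Gamma E\Gamma$ with
\begin{equation}\label{eq:chains}
\partial w_i=e_i+t^qe_i,\qquad i=1,\dots,\sigma .
\end{equation}
Invariant functions on $\widetilde\cB$ descend to $\widetilde\cB\times_\Gamma E\Gamma$. If they are continuous, they are bounded on the supports of the $w_i$.
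\medskip

\textit{The function $h$.} Choose $R_1>R_0$ such that $Y<R_1$ on every $w_i$. By Theorem \ref{thm:index} we may also require that every solution with mass in $[-|m|,|m|]$ and energy at least $R_1$ has index at least $j+3$.

Lemma \ref{lem:zeros} and Proposition \ref{prop:ps}, applied with mass zero, give numbers $R>R_1$ and $\delta>0$ such that $|dY|\geq\delta$ on $\{Y=R\}$. On this hypersurface we also have $|d\!\CS|\leq\sqrt{2R}$. We take $h$ with
\[
h'\geq1,\qquad h(y)=y\ \text{ for }y\leq R_1,\qquad h'(R)>|m|\sqrt{2R}/\delta .
\]
Then
\begin{equation}\label{eq:inward}
\langle\eta_h,dY\rangle>0\quad\text{on }\{Y=R\}.
\end{equation}
The zeros of $\eta_h$ in $\{R_1\leq Y\leq R\}$ form a compact subset of $\{R_1<Y<R\}$. By Lemma \ref{lem:zeros} they have Morse index at least $j+2$. A lower bound for the index is an open condition. So Lemma \ref{lem:perturb} gives an invariant function $p_1$, supported in $\{R_1<Y<R\}$, such that $\eta_h+dp_1$ has finitely many zeros in this region, all non-degenerate and of index at least $j+2$. We call them the \textit{high zeros}.
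\medskip

We can now define
\[
X:=\{Y\leq R\}\subset\widetilde\cB,\qquad S:=h(Y)-m\CS+p_0+p_1:X\longrightarrow\R .
\]
The function $S$ is $\Gamma$-invariant and satisfies $S\circ t=S-P$. Its critical points are the lifts of the low and of the high zeros. It satisfies the Palais--Smale condition. Indeed, a Palais--Smale sequence has a subsequence whose projection to $\cB$ converges, by Proposition \ref{prop:ps} and Lemma \ref{lem:perturb}(2), and the bound on $S$ leaves only finitely many sheets.

The space $X$ is complete, and by \eqref{eq:inward} it is preserved by the negative gradient semi-flow of $S$. Equivariant Morse theory \cite{Pal63,Was69} therefore applies to the sets $X^c:=\{S\leq c\}$. Up to equivariant homotopy, crossing a critical level attaches one cell $\Gamma\times_H\mathbb D^\lambda$ for each critical orbit $\Gamma/H$ of index $\lambda$ on that level. Here $\mathbb D^\lambda$ is the unit disc in the negative space of the Hessian.

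Fix a regular value $a$ of $S$. For a positive integer $\ell$ put $b:=a+\ell P$ and $\widetilde\cF_\ell:=\widetilde\cF\cap\{a<S<b\}$. Consider the map induced by inclusion
\[
\iota_\ell:H_j^\Gamma(\widetilde\cF_\ell)\longrightarrow H_j^\Gamma(X^b,X^a).
\]
The next two lemmas estimate its rank from opposite sides.

\begin{lemma}\label{lem:lower}
The rank of $\iota_\ell$ is at least $\ell$.
\end{lemma}

\begin{proof}
The domain of $\iota_\ell$ has dimension $\sigma\ell$. By the exact sequence of the triple $(X^b,X^a\cup\widetilde\cF_\ell,X^a)$, the kernel of $\iota_\ell$ is a quotient of $H^\Gamma_{j+1}(X^b,X^a\cup\widetilde\cF_\ell)$. Filter $X^b$ by the sets $X^c\cup\widetilde\cF_\ell$, with $c$ a regular value. The dimension of this group is then at most a sum of contributions, one from each critical orbit with value in $(a,b)$.

An orbit $\Gamma/H$ with $H\neq\Gamma$ contributes, by the Thom isomorphism,
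\[
\dim H^H_{j+1}(\mathbb D^\lambda,\partial\mathbb D^\lambda)=\dim H_{j+1-\lambda}(BH).
\]
Since $H$ has at most two elements, this number is at most $1$. For the high zeros it vanishes, because $\lambda\geq j+2$.

A fixed point of index $\lambda$ contributes
\[
\dim H_{j+1}^\Gamma\big(\mathbb D^\lambda,\partial\mathbb D^\lambda\cup\{0\}\big)=\dim H_j^\Gamma(\partial\mathbb D^\lambda).
\]
Its negative space is a sum of $\lambda$ non-trivial characters of $\Gamma$. Thus its Euler class $e\in H^\lambda(B\Gamma)$ is a product of non-zero linear forms. The Gysin sequence gives $H_\Gamma^*(\partial\mathbb D^\lambda)=H^*(B\Gamma)/(e)$, which has dimension at most $\lambda$ in every degree.

Each low zero has exactly $\ell$ lifts with value in $(a,b)$. By \eqref{eq:j} the contributions add up to at most $j\ell$. In view of \eqref{eq:sigma}, the rank is at least $(\sigma-j)\ell\geq\ell$.
\end{proof}

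\begin{lemma}\label{lem:upper}
The rank of $\iota_\ell$ is bounded independently of $\ell$.
\end{lemma}

\begin{proof}
The chains $w_i$ and all their translates lie over $X$. Write $S(e_i)$ for the value of $S$ at the point carrying $e_i$, and choose $W\geq0$ such that $S\leq S(e_i)+W$ on $w_i$ for every $i$. The domain of $\iota_\ell$ has as a basis the classes $t^ke_i$ with $a<S(t^ke_i)<b$.

Suppose that $S(t^ke_i)\leq b-W$. Then the chains $t^{k+nq}w_i$, $n\geq0$, all lie over $X^b$. By \eqref{eq:chains}, the cycle $t^ke_i$ is homologous over $X^b$ to $t^{k+nq}e_i$ for every $n\geq0$. For large $n$ the latter lies over $X^a$, and so $\iota_\ell(t^ke_i)=0$. At most $\sigma(W/P+1)$ elements of the basis remain.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For large $\ell$, Lemmas \ref{lem:lower} and \ref{lem:upper} contradict each other. Hence the energies of the solutions of \eqref{eq:main} are unbounded. By (U2), each solution is smooth in a suitable gauge.
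\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hol}]
Let $A$ be a non-flat solution whose holonomy group is not $SU(2)$. Its restricted holonomy group is a non-trivial, proper and connected Lie subgroup of $SU(2)$, hence a circle. The full holonomy group normalizes this circle. So on $M$, or on a double cover of $M$, there is a parallel unit section $\xi$ of the adjoint bundle such that $B_A=\beta\otimes\xi$ for a real one-form $\beta\neq0$. Equation \eqref{eq:main} becomes $*d\beta=m\beta$, and therefore $m\in\Sigma$. Thus, for $m\notin\Sigma$, every non-flat solution given by Theorem \ref{thm:main} has holonomy group $SU(2)$.
\end{proof}

\end{document}
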